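# Isoperimetry does not suffice for computing normalizing constants in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A log-Sobolev inequality is enough to sample efficiently from a density proportional to $e^{-U}$ on $\mathbb R^d$ when $\nabla U$ is Lipschitz. We show that it is not enough to compute the normalizing constant. With $\kappa$ the product of the Lipschitz and log-Sobolev constants, every randomized estimator needs $\exp(\widetilde\Omega(d\wedge\kappa))$ evaluations of $U$ and its derivatives. If $\kappa=d^\alpha$ with $\alpha>1$, the optimal number is $d^{\Theta(d)}$, even when an error of a factor $d^{cd}$ is allowed. No annealing path, and no other method, therefore has polynomial cost under the hypotheses that give polynomial-time sampling. For bounded $\kappa$ we prove that $\exp(O(\log^4d))$ evaluations suffice. The main steps are a log-Sobolev inequality for a measure concentrated near a randomly embedded torus, and a metric entropy bound for smoothed log-Sobolev measures.

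## 1 Introduction

Let $U:\mathbb R^d\to\mathbb R$ be a potential for which
$$Z:=\int_{\mathbb R^d}e^{-U(x)}\,dx,\qquad \pi(dx):=Z^{-1}e^{-U(x)}\,dx$$
are well defined. The overdamped Langevin diffusion
$$X_t=X_0-\int_0^t\nabla U(X_s)\,ds+\sqrt2\,B_t\tag{1}$$
converges to $\pi$ exponentially fast in relative entropy when $\pi$ satisfies a log-Sobolev inequality.

This paper asks whether that property allows $Z$ to be approximated at polynomial cost. The answer is no. In the worst case, the exponent in the cost of naive importance sampling can be improved by only a constant factor, although (1) produces accurate samples in polynomial time.

### 1.1 Motivation: thermodynamic integration without convexity

The standard approach joins a tractable potential $U_0$ to $U_1=U$ by a path $(U_t)$ and uses
$$\frac{Z_1}{Z_0}=\exp\Big\{-\int_0^1\frac{\int\partial_tU_t\,e^{-U_t}dx}{\int e^{-U_t}dx}\,dt\Big\}=\mathbb E\exp\Big\{-\int_0^1\partial_tU_t(Y_t)\,dt\Big\}.$$
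Here $Y$ is a Langevin diffusion in the moving potential, started at equilibrium. The second equality is Jarzynski's [14], and annealed importance sampling [20] is its discrete form.

Andrieu, Ridgway and Whiteley [2] proved that this approach has polynomial cost in $d$ when the $U_t$ are uniformly strongly convex. Their proof runs through Poincaré inequalities, and they suggested that convexity might be relaxed.

For sampling it has been: a log-Sobolev inequality for $\pi$ can replace strong convexity [23]. For integration there is a difficulty. Strong convexity passes from $U$ to the usual paths, such as $U+\lambda\|x\|^2$, whereas a log-Sobolev inequality need not. This leaves open whether some other path, perhaps built adaptively, or some method without a path, always works.

### 1.2 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. The letters $C,c$ denote positive universal constants whose values may change. For a probability measure $\mu$,
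$$\mu(f):=\int f\,d\mu,\qquad {\rm Ent}_\mu(f):=\mu(f\log f)-\mu(f)\log\mu(f),\qquad \mu_s:=\mu*N(0,sI).$$
We say that $\mu$ satisfies ${\rm LSI}(K)$ if ${\rm Ent}_\mu(f^2)\le2K\mu(\|\nabla f\|^2)$ for all $f\in C_c^\infty$. Relative entropy, quadratic Wasserstein distance and total variation distance are written ${\rm KL}$, $W_2$ and $\|\cdot\|_{\rm tv}$.

### 1.3 Assumptions

For $d\ge2$ and $\kappa\ge2$, let $\mathcal U(d,\kappa)$ be the set of $U\in C^2(\mathbb R^d)$ with $Z<\infty$ that satisfy the following.

**(A1)** (smoothness) $\|\nabla^2U(x)\|\le1$ for all $x$.

**(A2)** (isoperimetry) $\pi$ satisfies ${\rm LSI}(\kappa)$.

**(A3)** (location) $\pi(\|x\|^2)\le\kappa d$.

The constant in (A1) fixes the unit of length, so $\kappa$ is the usual condition number. Assumption (A3) follows from (A2) when $\pi$ is centred.

An *estimator* is a randomized procedure which knows $d$ and $\kappa$, queries $(U(x),\nabla U(x))$ at adaptively chosen points, and outputs $\widehat Z$. Only queries are counted. Let $Q(d,\kappa)$ be the least number of queries with which an estimator achieves $\mathbb P[1/2\le\widehat Z/Z\le2]\ge2/3$ for every $U\in\mathcal U(d,\kappa)$.

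### 1.4 Discussion of the literature and our approach

For strongly log-concave targets, [2] and [4] give polynomial bounds. Ge, Lee and Lu [8] obtain relative error $\varepsilon$ with $\widetilde O((d^{4/3}\kappa+d^{7/6}\kappa^{7/6})/\varepsilon^2)$ queries, and prove a lower bound $d^{1-o(1)}/\varepsilon^{2-o(1)}$. We know of no earlier superpolynomial lower bound under (A1)–(A3).

Beyond log-concavity, the available guarantees involve a whole path. The analysis in [21] uses log-Sobolev constants of the intermediate distributions. Guo, Tao and Chen [9] bound the cost by the Wasserstein action of the path, and draw a parallel with the equivalence of sampling and counting for self-reducible problems [15]. Geometric paths can behave badly [5, 9], but those results concern particular paths. Lower bounds against all algorithms are known for classes with no isoperimetric assumption [12, 13], where sampling is hard too.

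Under (A1)–(A3), sampling needs only $O_\nu(\kappa(\kappa d/\varepsilon)^\nu)$ queries for every $\nu>0$ [10], and the factor $\kappa$ is necessary [25].

Our lower bound puts most of the mass in a tube around a torus $\mathbb R^n/\Lambda$. The constant $Z$ measures the volume of this torus, but local exploration cannot distinguish the torus from its covers. The last step is the birthday argument for Simon's hidden subgroup problem [22]. Hastings [11] used local indistinguishability from covers to obtain lower bounds on classical simulation of adiabatic quantum computation. A background potential that leads to a known entrance is a familiar device in local search [1].

The main work is to carry this out in Euclidean space with a *global* log-Sobolev inequality and a condition number nearly linear in $d$. In particular, the ridge around the tube must not trap the diffusion. We use localization and Lyapunov-type estimates in the spirit of [18].

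The upper bound uses no annealing path to $\pi$. It learns a smoothed version of $\pi$ from samples and then compares densities. Quasi-polynomial learning by low-degree approximation after smoothing appears for Gaussian mixtures in [7]. Here polynomials are replaced by eigenfunctions of the diffusion associated with the current approximation to $\pi$.

### 1.5 Statement of main results

#### 1.5.1 An exponential lower bound

**Theorem 1.** *Let $d$ be sufficiently large, let $q$ be a prime with $\log d\le q\le d^{1/20}$, and set*
$$\Gamma:=\exp\Big(\frac{d\log^2q}{600\log d}\Big).$$
*For every estimator making at most $\Gamma$ queries there is $U\in\mathcal U(d,dq^{19})$ such that*
$$\mathbb P\big[\Gamma^{-1}\le\widehat Z/Z\le\Gamma\big]<3/5.$$
*The potential can be taken to be $C^\infty$ with $\min U=U(0)=0$. The result holds even if each query returns the derivatives of all orders.*

*Proof.* See section 3. ∎

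**Corollary 2.**

1. *For every fixed $\alpha>1$, $Q(d,d^\alpha)=d^{\Theta(d)}$. Moreover, for some $c_\alpha>0$ and all large $d$, no estimator with $d^{c_\alpha d}$ queries approximates $Z$ within a factor $d^{c_\alpha d}$ with probability $3/5$ throughout $\mathcal U(d,d^\alpha)$.*
2. *If $m:=d\wedge\kappa$ is sufficiently large, then $Q(d,\kappa)\ge\exp(m/\log^{20}m)$.*

*Proof.* See section A. ∎

Thus $Q$ is superpolynomial in $d$ already when $\kappa=(\log d)^{1+\delta}$, where sampling takes $d^{o(1)}$ queries.

*Remark 3.* The theorem covers thermodynamic integration, Jarzynski estimators, sequential Monte Carlo, nested sampling and learned transport maps, provided all evaluations of $U$, including those used for training, are counted. It also applies to the larger class defined by a Poincaré inequality. Up to $\Gamma^{1/4}$ free exact samples from $\pi$ would not help, because they can be simulated by Lemma 14.

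#### 1.5.2 A quasi-polynomial upper bound for bounded condition number

The next result shows that $\kappa$ has to grow in Theorem 1.

**Theorem 4.** *For $\varepsilon\in(0,1/2)$, there is an estimator using at most*
$$\exp(\kappa^{C\kappa}\log^4d)+(\kappa d/\varepsilon)^C$$
*queries such that $\mathbb P[|\widehat Z/Z-1|\le\varepsilon]\ge2/3$ for every $U\in\mathcal U(d,\kappa)$.*

*Proof.* See section A, which relies on section 4. ∎

*Remark 5.* Theorem 4 bounds queries, not running time. We do not know whether $Q$ is polynomial in $d$ for fixed $\kappa$. For $\kappa\ll d$, there is also a gap between the nearly exponential dependence on $\kappa$ in Corollary 2 and the doubly exponential dependence here. Numerical constants have not been optimized.

### 1.6 Example: score estimation for diffusion methods

Reverse diffusion methods, such as the one proposed in [9], use the path $(\pi_s)_{s\ge0}$ and require estimates of its scores $\nabla\log\pi_s$. The mean square of the score is at most $Cd/(1+s)$. Even a small constant fraction of this size is out of reach.

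**Proposition 6.** *For each $\alpha>1$ there are $\varepsilon,c'>0$ such that the following holds for large $d$ and $\kappa=d^\alpha$. No randomized procedure making at most $d^{c'd}$ queries can return, on input $(s,y)$, a vector $\widehat S(s,y)$ satisfying*
$$\mathbb E\|\widehat S(s,Y)-\nabla\log\pi_s(Y)\|^2\le\frac{\varepsilon^2d}{1+s},\qquad Y\sim\pi_s,$$
*for all $s\in(0,\kappa]$ and all $U\in\mathcal U(d,\kappa)$.*

*Proof.* See section A. ∎

Montanari and Vu [19] give conditional evidence that denoising can be hard when sampling is easy. Proposition 6 is an unconditional oracle statement, for targets on which (1) itself mixes rapidly.

## 2 A log-Sobolev inequality near a randomly embedded torus

Throughout sections 2, 3 and B, $d$ and $q$ are as in Theorem 1, and $o(1)$ refers to $d\to\infty$, uniformly in $q$. Set
$$n:=2\Big\lfloor\frac{d\log q}{200\log d}\Big\rfloor,\qquad k:=d-2n,\qquad R:=q^3,\qquad\eta:=q^{-3}.$$
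Then $n\le d/2000$, $d^n\le q^{d/100}$ and $\Gamma\le q^{n/5}$.

### 2.1 Preliminaries about the potential

#### 2.1.1 The random embedding

Call a subspace $H\subset\mathbb F_q^n$ *admissible* if it has no nonzero element with all coordinates in $\{-2,\dots,2\}$. For such $H$, put $\Lambda:=\{a\in\mathbb Z^n:a\bmod q\in H\}$. Let $(\xi_a)_{a\in\mathbb Z^n/\Lambda}$ be independent $N(0,I_k)$ vectors, which we call *labels*.

Fix a nonnegative $\psi\in C_c^\infty((-1,1))$ with $\sum_{j\in\mathbb Z}\psi(t-j)^2=1$. Define the $\Lambda$-periodic map
$$G(z):=\frac{q^2}{\sqrt d}\sum_{a\in\mathbb Z^n}\xi_a\prod_{j=1}^n\psi(z_j-a_j),\qquad z\in\mathbb R^n.$$
By admissibility, $G(z)\sim N(0,q^4I_k/d)$. Bounding the Gaussian density by its maximum gives
$$\mathbb P[\|N(0,\sigma^2I_k)-y\|\le t]\le(2t/q^2)^k\qquad\text{for }\sigma^2\ge q^4/d,\ y\in\mathbb R^k.\tag{2}$$

**Lemma 7.** *With probability $1-o(1)$, uniformly over admissible $H$, the following event $\mathcal G$ occurs. For all $z$, all unit vectors $v$ and all $a\in\mathbb Z^n\setminus\Lambda$,*
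$$\|G(z)\|\vee\|\partial_vG(z)\|\vee\|\partial_v^2G(z)\|\le R,\qquad\|G(z+a)-G(z)\|\ge q.$$

*Proof.* See section B. ∎

Assume $\mathcal G$ for the rest of section 2. Identify $\mathbb R^d$ with $\mathbb C^n\times\mathbb R^k$. For $z\in\mathbb R^n/\Lambda$ and $w=(t,w')\in\mathbb R^n\times\mathbb R^k$ with $\|w\|<11$, let
$$\Theta(z,w):=\Big(\big((R+t_j)e^{2\pi iz_j}\big)_{j\le n},\ G(z)+w'\Big).$$
The first component determines $t$ and $z\bmod\mathbb Z^n$. The separation in Lemma 7 then determines $z\bmod\Lambda$. Hence $\Theta$ is a diffeomorphism onto an open set $\mathcal T$, the *tube*. Its Jacobian is $\prod_j2\pi(R+t_j)$, and $\|D\Theta\|\le CR$.

Regard $z$ and $w$ as functions of $x\in\mathcal T$. Polar coordinates give, for unit $v$,
$$\|\partial_vz\|\le1/R,\qquad\|\partial_v^2z\|\le C/R^2,\qquad\|\partial_v^2t\|\le C/R.$$
By Lemma 7 and the chain rule,
$$\|\partial_vw\|\le2,\qquad\|\partial_v^2w\|\le C.\tag{3}$$

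Define $\rho:=\|w\|$ on $\mathcal T$ and $\rho:=11$ elsewhere. This function is 2-Lipschitz. Put $x_\star:=\Theta(0,0)$ and $r(x):=\|x-x_\star\|$. Then $r\ge\rho/2$ everywhere and $r\le R\sqrt d$ on $\mathcal T$.

#### 2.1.2 The potential

The background is a funnel towards $x_\star$:
$$F:=\log r^2+\frac{r^2}{dR^2}.$$
On $\mathcal T\cap\{\rho\ge1\}$ it satisfies
$$|F|\le2\log d,\qquad\|\nabla F\|\le5,\qquad\|\nabla^2F\|\le9.\tag{4}$$

The cross-section of the tube has profile $\varphi$. Let $\varphi'$ be the convolution of $\rho\mapsto\min\{\rho,(8-\rho)_+\}$ with a smooth even probability density supported in $[-\eta,\eta]$, and normalize by $\varphi=0$ on $[9,\infty)$. On $[0,\infty)$, $\varphi$ is nondecreasing, $-17\le\varphi\le0$ and $|\varphi''|\le1$. Moreover,
$$\begin{aligned}&\varphi'(\rho)=\rho\ \text{ on }[0,3],&&\varphi'\ge1\ \text{ on }[1,5],\\&\varphi''=-1\ \text{ on }[5,8-\eta],&&\varphi'\le2\eta\ \text{ on }[8-2\eta,\infty).\end{aligned}\tag{5}$$

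Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Define
$$U:=d\,\big[q^2\varphi(\rho)+\chi(\rho)F\big].\tag{6}$$
This potential will be rescaled in section 3.2. It is $C^\infty$ and equals $dF$ where $\rho\ge9$. Since $F\ge0$ where $\rho\ge2$, it attains its minimum $dq^2\varphi(0)$ at $x_\star$. By (3) and (4),
$$\|\nabla^2U\|\le Cdq^2.\tag{7}$$

Write $\mathcal E(f):=\pi(\|\nabla f\|^2)$ and $\omega:=1+r^2/(dR^2)$. Test functions in this section are smooth and constant outside a compact set. The Gaussian tails of $\pi$ justify all integrations by parts.

### 2.2 A Hardy inequality away from the torus

**Lemma 8.** *If $g$ vanishes on $\{\rho\le1\}$, then $\pi(g^2\omega)\le(8R^2/d)\,\mathcal E(g)$.*

*Proof.* For a vector field $b$, expanding $\pi(\|\nabla g-gb\|^2)\ge0$ and integrating by parts gives
$$\mathcal E(g)\ge\pi\big(g^2[\langle b,\nabla U\rangle-\operatorname{div}b-\|b\|^2]\big).\tag{8}$$
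We first show that
$$\mathcal E(g)\ge\frac d{4R^2}\pi(g^2\omega)\tag{9}$$
when $g$ is supported in one of three regions. Since $\omega\le2$ on $\mathcal T$, in the first two regions it suffices to prove $\mathcal E(g)\ge d\,\pi(g^2)$.

*The wall and ridge, $1\le\rho\le8-\eta$.* Fix $z$ and a unit vector $\theta\in\mathbb R^{n+k}$. The ray $\rho\mapsto\Theta(z,\rho\theta)$ is a straight line traversed at unit speed. The conditional law of $\rho$ on this ray has density proportional to $e^{-V(\rho)}$, where
$$V(\rho):=U(\Theta(z,\rho\theta))-\log J(\rho),\qquad J(\rho):=\rho^{n+k-1}\prod_{j\le n}(R+\rho\theta_j).$$
By (4),
$$V'=dq^2\varphi'+O(d\log d),\qquad V''=dq^2\varphi''+O(d\log d).$$
The error terms are $o(dq^2)$ because $q\ge\log d$. By (5), $V'\ge dq^2/2$ and $V''\le2dq^2$ on $[1,5]$, while $V''\le-dq^2/2$ on $[5,8-\eta]$. In both cases $(V')^2/4-V''/2\ge d$. Apply the one-dimensional form of (8) with $b=V'/2$, and average over $(z,\theta)$.

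*The outer layer, $8-2\eta\le\rho\le10$.* Put $\gamma:=\|\nabla F\|=2/r+2r/(dR^2)$. Wherever $r>0$,
$$\Delta F=\frac{2(d-2)}{r^2}+\frac2{R^2}\le\frac{d\gamma}r\le\frac{d\gamma^2}2.\tag{10}$$
Let $\mathbf e$ be the outward unit vector field along the rays. In this layer $\operatorname{div}\mathbf e=(\log J)'\ge d/20$. By (5) we also have $\|\nabla U/d-\nabla F\|\le4q^2\eta=4/q$. The field $b_0:=\nabla F-\mathbf e/20$ has norm at most 6, and
$$\frac{\langle b_0,\nabla U\rangle-\operatorname{div}b_0}d\ge\frac{\gamma^2}2-\frac\gamma{20}+\frac1{400}-\frac{24}q\ge\frac1{800}-\frac{24}q\ge\frac1{1000}.$$
With $b=10^{-5}d\,b_0$, the bracket in (8) is at least $cd^2\ge d$.

*The funnel, $\rho\ge9$.* Here $U=dF$. Take $b=d\nabla F/4$. By (10), the bracket in (8) is at least $d^2\gamma^2/16$. Since $\gamma^2\ge4\omega/(dR^2)$, this gives (9).

For general $g$, choose smooth functions $\phi_1,\phi_2,\phi_3$ of $\rho$, supported in $[0,8-\eta]$, $[8-2\eta,10]$ and $[9,11]$ respectively, with $\sum\phi_i^2=1$ and $\sum\|\nabla\phi_i\|^2\le C\eta^{-2}$. Applying (9) to each $\phi_ig$,
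$$\frac d{4R^2}\pi(g^2\omega)\le\sum_i\mathcal E(\phi_ig)=\mathcal E(g)+\pi\Big(g^2\sum_i\|\nabla\phi_i\|^2\Big)\le\mathcal E(g)+Cq^6\pi(g^2).$$
The last term can be absorbed on the left, because $d/R^2\ge q^{14}$. ∎

### 2.3 The normalizing constant and the log-Sobolev inequality

Define
$$z_0:=\int_{\|w\|<2}e^{-dq^2\varphi(\|w\|)}\prod_{j\le n}2\pi(R+t_j)\,dw.$$
This number depends on neither $H$ nor the labels.

**Proposition 9.** *For admissible $H$, on the event $\mathcal G$,*
$$\frac{z_0q^n}{|H|}\le Z\le\frac{2z_0q^n}{|H|},\qquad\pi(r^2)\le2dR^2,\qquad{\rm Ent}_\pi(f^2)\le Cq^{16}\mathcal E(f).$$

*Proof.* Let $\mathcal C:=\{\rho<2\}$. Fix smooth functions $\chi_1,\chi_2$ of $\rho$ with $\chi_1^2+\chi_2^2=1$ and $\|\nabla\chi_i\|\le C$, such that $\chi_1=0$ off $\mathcal C$ and $\chi_2=0$ on $\{\rho\le1\}$.

Lemma 8 gives $\pi(\chi_2^2\omega)\le CR^2/d\le1/2$. Hence $\pi(\mathcal C)\ge1/2$ and $\pi(r^2)\le2dR^2$. The torus has volume $q^n/|H|$, so $\int_{\mathcal C}e^{-U}dx=z_0q^n/|H|$. This proves the bounds on $Z$. In particular, $\log Z\le Cdq^2$.

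*Inside $\mathcal C$.* The conditional measure $\pi_{\mathcal C}$ is the image under $\Theta$ of a product measure. One factor is uniform on $(\mathbb R/q\mathbb Z)^n$ and satisfies ${\rm LSI}(q^2)$ by tensorization. The other has density proportional to $e^{-dq^2\|w\|^2/2}\prod_j(R+t_j)$ on a ball, and satisfies ${\rm LSI}(1)$ by the Bakry–Émery criterion. Since $\|D\Theta\|\le CR$, the measure $\pi_{\mathcal C}$ satisfies ${\rm LSI}(Cq^8)$. Consequently,
$$\begin{aligned}{\rm Ent}_\pi(\chi_1^2f^2)&=\pi(\mathcal C)\,{\rm Ent}_{\pi_{\mathcal C}}(\chi_1^2f^2)+\pi(\chi_1^2f^2)\log\frac1{\pi(\mathcal C)}\\&\le Cq^8\mathcal E(\chi_1f)+\pi(f^2).\end{aligned}\tag{11}$$

*Away from the torus.* The Euclidean log-Sobolev inequality [16, Thm. 8.14] implies
$$\int h^2\log\frac{h^2}{\int h^2dx}\,dx\le\frac1d\int\|\nabla h\|^2dx+\frac{d\log d}2\int h^2dx.$$
Take $g=\chi_2f$ and $h=g\,e^{-U/2}/\sqrt Z$. Then $\int\|\nabla h\|^2dx=\mathcal E(g)+\pi(g^2[\Delta U/2-\|\nabla U\|^2/4])$, so
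$${\rm Ent}_\pi(g^2)\le\frac{\mathcal E(g)}d+\pi\Big(g^2\Big[\frac{\Delta U}{2d}+\frac{d\log d}2+U+\log Z\Big]\Big).$$
By (6) and (7), the bracket is at most $Cdq^2\omega$. Lemma 8 yields
$${\rm Ent}_\pi(\chi_2^2f^2)\le Cq^8\mathcal E(\chi_2f).\tag{12}$$

*Combining the two.* Entropy is subadditive, so (11) and (12) give
$${\rm Ent}_\pi(f^2)\le Cq^8[\mathcal E(f)+\pi(f^2)].\tag{13}$$
If $\pi_{\mathcal C}(f)=0$, then Lemma 8 and the Poincaré inequality for $\pi_{\mathcal C}$ give
$$\pi(f^2)\le\pi(f^2\mathbb 1_{\mathcal C})+\frac{8R^2}d\mathcal E(\chi_2f)\le C\pi(f^2\mathbb 1_{\mathcal C})+\mathcal E(f)\le Cq^8\mathcal E(f).$$
Thus ${\rm var}_\pi(f)\le Cq^8\mathcal E(f)$ for every $f$. Rothaus' lemma [3, §5.1] states that
$${\rm Ent}_\pi(f^2)\le{\rm Ent}_\pi((f-\pi(f))^2)+2\,{\rm var}_\pi(f).$$
Applying (13) to $f-\pi(f)$ completes the proof. ∎

## 3 The query lower bound

In this section the estimator receives $x_\star$, or equivalently $\xi_0$. Each query returns all derivatives of the potential (6).

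### 3.1 Queries explore the torus locally

Call the elements $a\in\mathbb Z^n/\Lambda$ *cells*. The labels of $a$ are $\xi_{a+b}$ for $b\in\{0,1\}^n$. Two cells are *neighbours* if they differ by an element of $\{-1,0,1\}^n+\Lambda$. Cells which are not neighbours have disjoint sets of labels.

For $x=(u,y)\in\mathbb C^n\times\mathbb R^k$ with all $u_j\ne0$, write $u_j=(R+t_j)e^{2\pi i\zeta_j}$ with $t_j>-R$ and $\zeta\in[0,1)^n$. Say that $x$ *hits* $a$ if
$$\|(t,\ y-G(a+\zeta))\|<11.$$
Points with some $u_j=0$ hit no cell. Whether $x$ hits $a$ depends only on $x$ and the labels of $a$.

On $\mathcal G$, a point hits at most one cell. If it hits one, the answer to the query is a function of $x$, $\xi_0$ and the labels of that cell. If it hits none, the answer consists of the derivatives of $dF$. Neither formula involves $H$.

For a set $S$ of cells, define an oracle $O_S$ for *all* values of the labels. It uses the first formula if exactly one cell of $S$ is hit, and the second otherwise. It returns zero if the formula is undefined. When $S$ contains every cell we write $O$. On $\mathcal G$, this is the true oracle.

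**Lemma 10.** *Let $H$ be admissible, and let an estimator make $N$ queries to $O$. With probability at least $1-Nq^{n-d}$, every cell hit is a neighbour of $0$ or of a cell hit by an earlier query.*

*Proof.* Fix $i\le N$ and a cell $a$ which is not a neighbour of $0$. Let $E_{a,i}$ be the event that query $i$ hits $a$ and no earlier query hits a neighbour of $a$.

Let $S$ consist of the cells which are not neighbours of $a$. Run the estimator with the same random seed against $O_S$, and call its $i$th query $x_i'$. On $E_{a,i}$ the two runs agree up to the choice of query $i$, so $x_i'$ hits $a$.

However, $x_i'$ is independent of the labels of $a$. By (2), $\mathbb P[E_{a,i}]\le(22/q^2)^k\le q^{-d}$. Sum over $a$ and $i$. ∎

### 3.2 Proof of Theorem 1

Let $L=Cdq^2$ be the bound in (7). By Proposition 9, for admissible $H$ and on $\mathcal G$, the potential
$$x\mapsto U(x_\star+x/\sqrt L)-dq^2\varphi(0)$$
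belongs to $\mathcal U(d,dq^{19})$ and has minimum $0$ at the origin. Its normalizing constant is a known multiple of $Z$.

Suppose the theorem fails. Then some estimator, given $x_\star$ and making $N\le q^{n/5}$ queries to (6), approximates $Z$ within a factor $q^{n/5}$ with probability at least $3/5$ whenever $H$ is admissible and $\mathcal G$ holds.

*Simulation.* We run this estimator using only read access to the table $(\xi_a)_{a\in\mathbb F_q^n}$, which is constant on cosets of the unknown $H$. The simulator keeps a set $\mathcal A\subset\mathbb F_q^n$, initially $\{0\}$. At each query it reads the entries at $\mathcal A+\{-1,0,1,2\}^n$ and tests the cells in $\mathcal A+\{-1,0,1\}^n$. If any is hit, it takes the first in a fixed order, adds it to $\mathcal A$, and answers from its labels. Otherwise it answers with the derivatives of $dF$.

The simulator reads at most $4^nN$ distinct addresses. By Lemmas 7 and 10, for every admissible $H$, with probability $1-o(1)$ the event $\mathcal G$ holds and all the simulator's answers are correct.

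*Two cases.* In the first case $H=\{0\}$. In the second, $H$ is a uniformly random subspace of dimension $n/2$. It contains a given nonzero vector with probability at most $q^{-n/2}$, so it is admissible with probability at least $1-5^nq^{-n/2}=1-o(1)$.

By Proposition 9, a successful estimate is at least $z_0q^{4n/5}$ in the first case and at most $2z_0q^{7n/10}$ in the second. For the simulated estimator, the probabilities of $\{\widehat Z\ge z_0q^{4n/5}\}$ in the two cases therefore differ by at least $1/5-o(1)$.

*Coupling.* Generate labels when they are first read, using the same sequence of Gaussian vectors and the same seed in both cases. The runs agree until two distinct addresses in one coset of the random $H$ are read. The addresses read in the first case are independent of this $H$. Hence the runs differ with probability at most
$$(4^nN)^2q^{-n/2}\le16^nq^{-n/10}=o(1).$$
This is a contradiction. ∎

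## 4 Quantitative covering bound for the smoothed measures

### 4.1 Set-up and main result

Let $\mathcal P$ be the set of measures $\pi$ with $U\in\mathcal U(d,\kappa)$. Write $A$ for any quantity of the form $\kappa^{C\kappa}$, where $C$ may change between appearances.

**Theorem 11.** *For $\delta\in(0,1/2]$, the set $\{\pi_{1/4}:\pi\in\mathcal P\}$ contains a $\delta$-net in total variation whose size $\mathcal N$ satisfies*
$$\log\mathcal N\le\exp\big(A\log^4(d/\delta)\big).$$

We use the following standard facts [3, Chs. 5 and 9]. Let $\mu\propto e^{-V}$ satisfy ${\rm LSI}(K)$, and let $P_t$ be its Langevin semigroup.

**(S1)** ${\rm Cov}(\mu)\preceq KI$, and $\mu(g-\mu(g)\ge t)\le e^{-t^2/(2K)}$ for 1-Lipschitz $g$. Also
$$W_2^2(\nu,\mu)\le2K\,{\rm KL}(\nu|\mu)\le K^2\nu\big(\|\nabla\log(d\nu/d\mu)\|^2\big).$$

**(S2)** ${\rm KL}(\nu P_t|\mu)\le e^{-2t/K}{\rm KL}(\nu|\mu)$, and $\|P_tf\|_{L^p(\mu)}\le\|f\|_{L^2(\mu)}$ for $p\le1+e^{2t/K}$.

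**(S3)** If $\nabla^2V\succeq-2I$, Wang's Harnack inequality [24] and its logarithmic form give, for $p\ge2$,
$$|P_1f(x)|^p\le P_1(|f|^p)(y)\,e^{3\|x-y\|^2},\qquad{\rm KL}(\nu P_1|\mu)\le2W_2^2(\nu,\mu).$$

### 4.2 Spectral and smoothing estimates

**Lemma 12.** *Let $\mu\propto e^{-V}$ on $\mathbb R^D$ satisfy ${\rm LSI}(K)$ with $K\ge2$, $\|\nabla^2V\|\le2$ and $\mu(\|x\|^2)\le KD$. For each $\lambda\ge1$ there is a subspace $E\subset L^2(\mu)$ with $\dim E\le(KD)^{CK\lambda}$ whose orthogonal projection $\Pi$ satisfies*
$$\mu((g-\Pi g)^2)\le\lambda^{-1}\mu(\|\nabla g\|^2)$$
*for all Lipschitz $g$.*

*Proof.* Take $p=100KD$. Integrate the Harnack inequality over $\{\|y\|^2\le2KD\}$, which has mass at least $1/2$. This gives
$$|P_1f(x)|^2\le Ce^{\|x\|^2/(8KD)}\|f\|_{L^p(\mu)}^2.$$
By (S2), with $t=(K/2)\log p$,
$$|P_{t+1}f(x)|^2\le Ce^{\|x\|^2/(8KD)}\|f\|_{L^2(\mu)}^2.$$
The exponential has $\mu$-integral at most $C$ by (S1). Hence $P_{t+1}$ has Hilbert–Schmidt norm at most $C$. The negative of the generator therefore has discrete spectrum $(\lambda_j)$, with $\sum_je^{-2(t+1)\lambda_j}\le C$. Let $E$ be spanned by the eigenfunctions with $\lambda_j\le\lambda$. ∎

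**Lemma 13.** *Let $\pi,\hat\pi\in\mathcal P$, and let $V_s,\hat V_s$ be the potentials of $\pi_s,\hat\pi_s$.*

1. *For $s\le1/4$, $\pi_s$ satisfies ${\rm LSI}(2\kappa)$, $\pi_s(\|x\|^2)\le2\kappa d$ and $\|\nabla^2V_s\|\le2$.*
2. *For $1/8\le s\le1/4$, $\|\nabla^2V_s(y)-\nabla^2V_s(y')\|_{\rm HS}\le C\|y-y'\|$.*
3. *For $\tau>0$ and $s'=s+2\tau\le1/4$,*
$$\hat\pi_{s'}\big(\|\nabla(V_{s'}-\hat V_{s'})\|^2+\|\nabla^2(V_{s'}-\hat V_{s'})\|_{\rm HS}^2\big)\le C\tau^{-3}W_2^2(\pi_s,\hat\pi_s).$$

*Proof.* For a measure $\mu$, put $\mu^y(dx)\propto e^{-\|x-y\|^2/(2\tau)}\mu(dx)$. The gradient and Hessian of the potential of $\mu_\tau$ at $y$ are
$$\frac{y-{\rm mean}(\mu^y)}\tau,\qquad\frac I\tau-\frac{{\rm Cov}(\mu^y)}{\tau^2}.\tag{14}$$
For $\mu=\pi$ and $\tau=s$, the Cramér–Rao and Brascamp–Lieb inequalities place the covariance between $sI/(1+s)$ and $sI/(1-s)$. This gives the Hessian bound in part 1. The other claims hold because log-Sobolev constants are subadditive under convolution and the second moment increases by $sd$.

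Now let $\mu,\nu$ have potentials with Hessian norm at most 2, and let $\tau\le1/4$. All the measures $\mu^y,\nu^y$ satisfy ${\rm LSI}(2\tau)$ by the Bakry–Émery criterion. Take any two of them, at $W_2$-distance $\ell$. Their means differ by at most $\ell$.

Couple their centred versions $Y,Y'$ so that $\mathbb E\|Y-Y'\|^2\le\ell^2$. The covariances differ by $\mathbb E[Y(Y-Y')^\top]+\mathbb E[(Y-Y')Y'^\top]$. For any scalar random variable $\sigma$ we have $\|\mathbb E[Y\sigma]\|^2\le2\tau\,\mathbb E\sigma^2$, and likewise for $Y'$. Summing over coordinates, the covariances differ by at most $2\sqrt{2\tau}\,\ell$ in Hilbert–Schmidt norm.

By (S1), $W_2(\mu^y,\mu^{y'})\le2\|y-y'\|$. Part 2 follows from (14) with $\mu=\pi_{s-1/8}$ and $\tau=1/8$.

For part 3, take $\mu=\pi_{s+\tau}$ and $\nu=\hat\pi_{s+\tau}$. By (S1) and the chain rule for relative entropy, and then by its convexity,
$$\int W_2^2(\nu^y,\mu^y)\,\nu_\tau(dy)\le4\tau\,{\rm KL}(\nu|\mu)\le2W_2^2(\pi_s,\hat\pi_s).$$
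Substitute the mean and covariance estimates into (14). ∎

### 4.3 Proof of Theorem 11

Write $d_s(\pi,\pi'):=W_2(\pi_s,\pi'_s)$. The proof repeatedly halves diameters, at the price of a little extra smoothing.

**Claim.** *Let $s\ge1/8$, $s'=s+2\tau\le1/4$ and $\ell\ge\delta/2$. Any $\mathcal B\subset\mathcal P$ of $d_s$-diameter at most $\ell$ can be partitioned into $M$ sets of $d_{s'}$-diameter at most $\ell/2$, where $\log M\le\exp(A\tau^{-3}\log(d/\delta))$.*

Fix $\hat\pi\in\mathcal B$, and put $\nu=\hat\pi_{s'}$ and $\hat V=\hat V_{s'}$. For $\pi\in\mathcal B$ put $V=V_{s'}$. Let $X$ and $\hat X$ solve (1) with potentials $V$ and $\hat V$, the same Brownian motion, and the same initial point $X_0\sim\nu$. The process $\hat X$ is stationary and does not depend on $\pi$.

Take $T=1+\kappa\log(2048\kappa)$. By (S1)–(S3),
$$W_2^2({\rm Law}(X_T),\pi_{s'})\le8\kappa e^{-(T-1)/\kappa}\ell^2=(\ell/16)^2.\tag{15}$$
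We approximate $Y:=X_T-\hat X_T$ by an element of a finite set which does not depend on $\pi$.

*Size and derivatives of $Y$.* Gronwall's inequality, the stationarity of $\hat X$ and Lemma 13 give, for $t\le T$,
$$\mathbb E\|X_t-\hat X_t\|^2\le A\tau^{-3}\ell^2.\tag{16}$$
Put $\Delta_t:=\nabla^2V(X_t)-\nabla^2\hat V(\hat X_t)$. Adding and subtracting $\nabla^2V(\hat X_t)$, and using parts 2 and 3 of Lemma 13, we get $\mathbb E\|\Delta_t\|_{\rm HS}^2\le A\tau^{-3}\ell^2$.

Let $J_{u,t}$ solve $\partial_tJ_{u,t}=-\nabla^2V(X_t)J_{u,t}$ with $J_{u,u}=I$, and define $\hat J_{u,t}$ similarly. Both have norm at most $e^{2(t-u)}$, and
$$J_{u,T}-\hat J_{u,T}=-\int_u^TJ_{t,T}\Delta_t\hat J_{u,t}\,dt.$$
Therefore
$$\mathbb E\|J_{u,T}-\hat J_{u,T}\|_{\rm HS}^2\le A\tau^{-3}\ell^2.\tag{17}$$

*Reduction to finitely many variables.* Divide $[0,T]$ into $m$ intervals $I_j$ of length $h=T/m$. Write the Brownian increments over them as $\sqrt h\,\beta_j$, and put $\bar Y:=\mathbb E[Y\mid X_0,\beta_1,\dots,\beta_m]$.

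Replacing $B$ by its piecewise linear interpolation changes $X_T$ and $\hat X_T$ by at most $A\sqrt{dh}$ in $L^2$, by Gronwall's inequality. Conditional expectation is the best $L^2$ approximation. So we can choose $m\le Ad/\delta^2$, independently of $\pi$, such that
$$\|Y-\bar Y\|_{L^2}\le\ell/16.\tag{18}$$

With the Brownian bridges on the $I_j$ held fixed,
$$\partial_{X_0}Y=J_{0,T}-\hat J_{0,T},\qquad\partial_{\beta_j}Y=\sqrt{2/h}\int_{I_j}(J_{u,T}-\hat J_{u,T})\,du.$$
These derivatives are bounded, and the bridges are independent of $(X_0,\beta)$. Jensen's inequality and (17) thus give
$$\mathbb E\|\nabla\bar Y\|_{\rm HS}^2\le A\tau^{-3}\ell^2.$$
This bound is proportional to $\ell^2$, so the same spectral cutoff works at every scale $\ell$.

*Projection and covering.* Apply Lemma 12 to $\nu\otimes N(0,I_{dm})$ with $K=2\kappa$ and $\lambda=A\tau^{-3}$. We obtain a space $E$, independent of $\pi$, such that, projecting each coordinate,
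$$\|\bar Y-\Pi\bar Y\|_{L^2}\le\ell/16,\qquad\dim E\le\exp\big(A\tau^{-3}\log(d/\delta)\big).\tag{19}$$
By (16), $\Pi\bar Y$ lies in the ball of radius $A\tau^{-3/2}\ell$ in $E^d$. This ball has an $(\ell/16)$-net of size at most $(A\tau^{-3/2})^{d\dim E}$.

Assign $\pi$ to a net point $Y'$ nearest to $\Pi\bar Y$. By (15), (18) and (19),
$$W_2\big(\pi_{s'},{\rm Law}(\hat X_T+Y')\big)\le\ell/4.$$
Measures assigned to the same point are within $d_{s'}$-distance $\ell/2$. This proves the claim.

By (A3), $\mathcal P$ has $d_{1/8}$-diameter at most $2\sqrt{\kappa d}$. Apply the claim $j:=\lceil\log_2(4\sqrt{\kappa d}/\delta)\rceil$ times, with $\tau=1/(32j)$. The resulting sets have $d_{3/16}$-diameter at most $\delta/2$. The logarithm of their number is at most
$$j\exp\big(Aj^3\log(d/\delta)\big)\le\exp\big(A\log^4(d/\delta)\big).$$
For $\pi,\pi'$ in the same set, ${\rm KL}(\pi_{1/4}|\pi'_{1/4})\le8\,d_{3/16}(\pi,\pi')^2\le2\delta^2$. By Pinsker's inequality, one representative from each set gives the required net. ∎

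## A Proofs for section 1

Write $\mathsf h$ for differential entropy, so that $\log Z=\mathsf h(\pi)-\pi(U)$. For $U\in\mathcal U(d,\kappa)$, integration by parts gives
$$\pi(\nabla U)=0,\qquad\pi(\|\nabla U\|^2)\le d,\qquad\pi(\|\nabla U\|^4)\le d(d+2).\tag{20}$$

**Lemma 14.** *For $U\in\mathcal U(d,\kappa)$ and $\delta\in(0,1/2)$, a sample within total variation distance $\delta$ of $\pi$ can be produced with $C\kappa^2d\,\delta^{-2}\log(\kappa d/\delta)$ queries.*

*Proof.* For $\nu=N(0,I)$, Taylor's formula, (A3) and (20) give
$${\rm KL}(\nu|\pi)=\nu(U)-\pi(U)+\mathsf h(\pi)-\mathsf h(\nu)\le3\kappa d.$$
By [23, Thm. 1], after $j$ Euler steps for (1) of size $h\le1/(4\kappa)$, the relative entropy is at most $e^{-jh/\kappa}{\rm KL}(\nu|\pi)+8h\kappa d$. Take $h=\delta^2/(8\kappa d)$ and use Pinsker's inequality. ∎

**Proof of Corollary 2.** For the lower bound in part 1, put $b=\min\{(\alpha-1)/19,1/20\}$ and apply Theorem 1 with a prime $q\in[d^b/2,d^b]$.

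For the upper bound, (A1) gives $Z\ge(2\pi)^{d/2}e^{-U(x)}$ for every $x$. The centred ball of radius $2\sqrt{\kappa d}$ has mass at least $3/4$ and volume $v\le(8\pi e\kappa)^{d/2}$. If $Y$ is uniform on it, then $ve^{-U(Y)}$ has mean in $[3Z/4,Z]$ and second moment at most $(4e\kappa)^{d/2}Z^2$. Chebyshev's inequality gives $Q(d,\kappa)\le C(4e\kappa)^{d/2}$.

For part 2, apply Theorem 1 in dimension $d'=\lfloor m/(2\log m)^{19}\rfloor$ with a prime $q\in[\log m,2\log m]$. Then $d'q^{19}\le\kappa$, and $\log\Gamma\ge m/\log^{20}m$ for large $m$. Appending $d-d'$ independent standard Gaussian coordinates preserves (A1)–(A3) and multiplies $Z$ by a known number. ∎

**Proof of Theorem 4.** We describe the estimator using exact samples from $\pi$. By Lemma 14, $M$ such samples can be replaced by approximate ones at a cost polynomial in $M,\kappa,d$, changing the success probability by at most $0.01$.

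Let $p$ be the density of $\pi_{1/4}$. Given $\mathcal N$ candidate densities, one of them within distance $\delta$ of $p$, Yatracos' minimum distance estimate $\hat p$ from $M$ samples satisfies
$$\mathbb E\|\hat p-p\|_{\rm tv}\le3\delta+C\sqrt{\log(2\mathcal N)/M};$$
see [6, Chs. 6–7]. Use the net of Theorem 11, which does not depend on $U$, with $\delta$ a small constant. With $M=\exp(A\log^4d)$ samples we obtain a known density $\hat p$ such that $\|\hat p-p\|_{\rm tv}\le10^{-3}$ with probability at least $0.99$. Condition on this event.

Define
$$w(y):=\frac{Zp(y)}{\hat p(y)}=\frac{(2/\pi)^{d/2}}{\hat p(y)}\int e^{-U(x)-2\|x-y\|^2}dx.$$
The potential in this integral has Hessian between $3I$ and $5I$. By (20) and (A3), its gradient at $y$ has norm at most $\|y\|+\sqrt{\kappa d}$. Gradient descent followed by [8, Thm. 1.1] therefore evaluates $w(y)$ to relative accuracy $\varepsilon/100$, with failure probability $\theta$, at a cost polynomial in $d$, $\kappa$, $\|y\|$, $1/\varepsilon$ and $\log(1/\theta)$. We need $O(\varepsilon^{-2})$ evaluations. With probability $0.99$, all of them succeed and all their arguments have polynomially bounded norm.

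For $Y\sim\hat p$ we have $\mathbb E|w(Y)/Z-1|\le0.002$. So with probability $0.99$, one evaluation gives a number $z$ with $1/2\le Z/z\le2$. Now use the bridge sampling identity [17]
$$\frac Zz=\frac{\int\min(w/z,1)\,\hat p\,dy}{\int\min(1,z/w)\,p\,dy}.$$
Both minima lie in $[0,1]$, and both integrals are at least $\frac12\int\min(p,\hat p)\,dy\ge0.49$. Thus $C\varepsilon^{-2}$ samples from each of $p$ and $\hat p$ give relative error at most $\varepsilon$ with probability $0.99$. The failure probabilities sum to less than $1/3$. ∎

**Proof of Proposition 6.** Write $Y=X+\sqrt s\,\xi$ with $X\sim\pi$ and $\xi\sim N(0,I)$ independent. Then
$$-\nabla\log\pi_s(Y)=\mathbb E[\nabla U(X)\mid Y]=\mathbb E[\xi\mid Y]/\sqrt s.$$
By (20) and Jensen's inequality,
$$\pi_s(\|\nabla\log\pi_s\|^4)\le Cd^2/(1+s)^2.\tag{21}$$
By (A3), $\mathsf h(\pi_\kappa)=\frac d2\log\kappa+O(d)$. De Bruijn's identity therefore gives
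$$\log Z=\frac d2\log\kappa-\pi(U)-\frac12\int_0^\kappa\pi_s(\|\nabla\log\pi_s\|^2)\,ds+O(d).$$
Since ${\rm var}_\pi(U)\le\kappa d$, an average over $\lceil\kappa\rceil$ samples estimates $\pi(U)$ with mean absolute error at most $\sqrt d$.

Suppose the procedure $\widehat S$ exists. Draw $s$ with density proportional to $1/(1+s)$ on $(0,\kappa]$, and then draw $Y\sim\pi_s$. Average $\lceil\varepsilon^{-2}\rceil$ independent copies of
$$\log(1+\kappa)\,(1+s)\,\|\widehat S(s,Y)\|^2.$$
By (21) and Cauchy–Schwarz, this estimates the integral with mean absolute error at most $C\varepsilon d\log\kappa$.

We obtain $\mathbb E|\log\widehat Z-\log Z|\le Cd+C\varepsilon\alpha d\log d$. Take $\varepsilon$ to be a small multiple of $c_\alpha/\alpha$, and $c'=c_\alpha/2$. Markov's inequality and Lemma 14 now contradict part 1 of Corollary 2. ∎

## B Proof of Lemma 7

Let $\Phi(z):=\big(\prod_j\psi(z_j-a_j)\big)_{a\in\mathbb Z^n}$, a unit vector in $\ell^2$. Then
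$$\langle\Phi(z),\Phi(z')\rangle=\prod_j\mathsf k(z_j,z_j'),\qquad\mathsf k(t,t'):=\sum_{i\in\mathbb Z}\psi(t-i)\psi(t'-i).$$

*Derivatives.* Fix a unit vector $v$, and consider $\sum_j\log\mathsf k(z_j+sv_j,z_j+tv_j)$ near $s=t=0$. Its value and first derivatives vanish there, because $\mathsf k\le1$ with equality on the diagonal. Its derivatives of order $2\le l\le6$ there are bounded by $C\sum_j|v_j|^l\le C$. Exponentiating and applying $\partial_s^l\partial_t^l$ shows that
$$\|\partial_v^l\Phi(z)\|\le C,\qquad l\le3.$$
Polarization gives the same bound for mixed directional derivatives. By admissibility, the indices contributing near any given $z$ are distinct modulo $\Lambda$. These norms are therefore unchanged when indices are identified modulo $\Lambda$.

For $l\le2$, consider the Gaussian process $q^{-2}\sqrt d\,\langle y,\partial_v^lG(z)\rangle$, indexed by $z\in[0,q]^n$ and unit vectors $v\in\mathbb R^n$, $y\in\mathbb R^k$. It has bounded variance, and its canonical metric is at most $C$ times the Euclidean one. Its covering numbers at scale $\varepsilon\le1$ are at most $(qn)^n(C/\varepsilon)^d$. By Dudley's entropy bound, its expected supremum is at most
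$$C\sqrt{d+n\log d}\le C\sqrt{d\log q}.$$
By Markov's inequality, the supremum is at most $q\sqrt d$ with probability $1-o(1)$. This is the first assertion.

*Separation.* For an integer $j$, $\mathsf k(t,t+j)$ vanishes if $|j|\ge2$ and is at most $1/2$ if $|j|=1$. A nonzero coset $a+\Lambda$ has at most one element in $\{-1,0,1\}^n$. Hence corresponding coordinates of $G(z)$ and $G(z+a)$ have correlation at most $1/2$. By (2),
$$\mathbb P[\|G(z+a)-G(z)\|\le3q]\le(6/q)^k.$$
Take a union bound over cosets and over the grid of spacing $1/(q^2n)$ in $[0,q)^n$. There are at most $(q^4n)^n\le q^{d/50}$ pairs, so the total probability is $o(1)$.

Modulo $q\mathbb Z^n$, every $z$ is within $q^{-2}$ of the grid. By the first assertion, moving to the grid changes $G(z+a)-G(z)$ by at most $2Rq^{-2}=2q$. This proves the second assertion. ∎
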